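\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ang}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{Rough global solutions of the nonradial defocusing $3d$ wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The defocusing wave equation in $1+3$ dimensions with power $3\le p<5$ is critical in $\dot H^{s_p}\times\dot H^{s_p-1}$, where $s_p=\frac32-\frac2{p-1}$. We prove that it is globally well posed in $H^s\times H^{s-1}$ for $s_p+\frac{5-p}{2(9p-1)}<s<1$. No symmetry, smallness or a priori bound is assumed, and the threshold is always within $\frac1{26}$ of a derivative of scaling. The proof combines a bilinear estimate coming from the energy flux through null planes with a space-time interaction Morawetz estimate in three dimensions.
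\end{abstract}

\maketitle

\section{Introduction}

We study real solutions of the Cauchy problem
\begin{equation}\label{eq}
u_{tt}-\Delta u+F(u)=0,\qquad \vec u(0)=(u_0,u_1),\qquad F(u)=|u|^{p-1}u,
\end{equation}
on $\R^{1+3}$, with $3\le p<5$. Here $\vec u=(u,u_t)$, and we write $\HH^s=H^s\times H^{s-1}(\R^3)$. Regular solutions conserve the energy
\[
\int_{\R^3}\tfrac12u_t^2+\tfrac12|\nabla u|^2+G(u)\,dx,\qquad G(u)=\frac{|u|^{p+1}}{p+1}.
\]
The scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$ preserves the equation and the $\dot H^{s_p}\times\dot H^{s_p-1}$ norm, where
\[
s_p=\frac32-\frac2{p-1}\in\Big[\frac12,1\Big).
\]
The problem is locally well posed in $\HH^s$ for $s_p\le s<1$ \cite{LS}, and these solutions are expected to be global. They may have infinite energy, and no conserved quantity is known at their regularity. For this reason the nonradial theory at the critical regularity takes an a priori bound on the solution as a hypothesis. Our result requires no such hypothesis, at the cost of a small amount of extra regularity.

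\begin{thm}\label{main}
Let $3\le p<5$ and
\[
s_*:=s_p+\frac{5-p}{2(9p-1)}<s<1 .
\]
For every $(u_0,u_1)\in\HH^s$ the solution of \eqref{eq} is global, and $\vec u\in C(\R;\HH^s)$. For each $T$ the solution map is Lipschitz from bounded subsets of $\HH^s$ to $C([-T,T];\HH^s)$. For every $s'<s$ there is $C=C(p,s,s')$ such that
\[
\|\vec u(t)\|_{\HH^{s'}}\le C\big(1+|t|+\|\vec u(0)\|_{\HH^s}\big)^C .
\]
In particular, the critical norm of $\vec u(t)$ grows at most polynomially.
\end{thm}

\begin{rem}
Theorem~\ref{main} falls short of the full conjecture, which is global existence and scattering in the critical space. We prove nothing for $s_p\le s\le s_*$, and we do not prove scattering. The gap $s_*-s_p$ equals $\frac1{26}$ at $p=3$ and decreases to $0$ as $p\to5$. It has two sources: the limited smoothness of $F$ at $0$, and a low amplitude error in the Morawetz estimate. All powers are treated alike, and we make no use of the fact that $F$ is a polynomial when $p=3$.
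\end{rem}

\subsection{History of the problem}
Global existence for smooth data is due to J\"orgens \cite{J}. Dodson and Lawrie \cite{DL} showed that a radial solution of the cubic equation, of either sign, is global and scatters if its critical norm stays bounded. Shen \cite{Sh1} obtained the same conclusion for $3<p<5$. In that range, Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} removed the symmetry assumption for the defocusing sign but kept the a priori bound. Dodson removed the a priori bound for radial data \cite{D1,D2}, and for nonradial data in an $L^1$-based critical Besov space \cite{D3}.

For general data in $L^2$-based Sobolev spaces, Kenig, Ponce and Vega \cite{KPV} used Bourgain's Fourier truncation method \cite{B} to construct global solutions below the energy space. Their threshold is $\frac34$ for $p=3$ and $\frac{17}{18}$ for $p=4$; see also \cite{GP,BC,Sh2}. Roy \cite{R} reached $s>\frac{13}{18}$ for $p=3$. These are the best published nonradial results that we know. Theorem~\ref{main} gives $\frac7{13}\approx0.538$ for $p=3$ and $\frac{89}{105}\approx0.848$ for $p=4$, while the scaling exponents are $0.5$ and $\frac56\approx0.833$.

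The work closest to ours in method is that of Su and Zhao \cite{SZ} on the cubic Schr\"odinger equation. They combine the $I$-method \cite{CKSTT1} with a long-time bilinear estimate and an induction on frequency, and they suggest that these ideas should extend to the cubic wave equation. We follow their overall strategy, which has a radial precursor in \cite{D4}. Their induction relies on the frequency support properties of a polynomial nonlinearity, which are not available for general $p$.

\subsection{Outline of the proof}
We work on a unit time interval and follow the energy of $v=P_{\le N}u$ for a large $N$. Its flux through null planes controls the product of $v$ with any high frequency free wave (Section~\ref{bil}). The proof of this fact uses plane wave decompositions and angular orthogonality, as in \cite{Ta,KRT}.

In Section~\ref{reg} we use the bilinear estimate to show that high frequencies evolve almost linearly. This holds up to a source term produced by the low frequencies, whose effect at frequency $K$ decays only like $K^{-p}$. Section~\ref{cons} deduces that the energy and the flux of $v$ are almost conserved.

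The size of the source is governed by how long $v$ can stay concentrated, which the flux does not limit. In Section~\ref{mor} we bound this time by pairing the energy-momentum tensor with itself at two different space-time points. This is an interaction Morawetz estimate in the spirit of \cite{CKSTT2}. It also borrows the use of space-time weights from \cite{N} and of products of divergence-free tensors from \cite{Se}. The lower order term in the resulting identity has no sign. We absorb it into the potential energy, except where the amplitude is small. Section~\ref{end} closes the bootstrap.

\section{Preliminaries}

\subsection{Harmonic analysis}
The letters $J,K,L,N$ denote dyadic numbers $\ge1$. Fix a radial $\psi\in C_0^\infty(\{|\xi|<2\})$ with $\psi=1$ on $|\xi|\le1$. Let $P_{\le K}$ have symbol $\psi(\xi/K)$. Put $P_1=P_{\le1}$ and $P_K=P_{\le K}-P_{\le K/2}$ for $K\ge2$, and write $u_K=P_Ku$ and $u_{\le K}=P_{\le K}u$. (From now on $u_1$ means $P_1u$.) The \emph{spectrum} of a function is the support of its spatial Fourier transform. The exponent $\e>0$ is arbitrarily small, and implicit constants may depend on it. Define
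\[
\varrho_L(y)=L^3\ang{Ly}^{-10},\qquad \tilde u_L=(\varrho_L*|u_L|^2)^{1/2},\qquad U_K=\sum_{L\le K}\tilde u_L .
\]
We have $\varrho_L*\varrho_{L'}\lesssim\varrho_{L'}$ for $L'\le L$. The reproducing formula for $u_L$ gives
\begin{equation}\label{peetre}
|\nabla^ju_L(x+y)|\lesssim_j L^j\ang{Ly}^{10}\,\tilde u_L(x).
\end{equation}
Let $Q_K$ have symbol $q(\xi/K)$, where $q\in C_0^\infty(\R^3\setminus\{0\})$ is radial and equals $1$ on $\frac14\le|\xi|\le4$. The next lemma is a pointwise form of the composition estimates in \cite{RS}.

\begin{lem}\label{comp}
For $J\le K$,
\[
|Q_KF(u_{\le J})|\lesssim K^\e\sum_{L\le J}(L/K)^p\,U_L^{p-1}\tilde u_L .
\]
\end{lem}

\begin{proof}
Fix $x$. Put $g(y)=u_{\le J}(x+y)$ and $U=U_J(x)$, which we may assume is positive. Define $\nu$ by $U\nu^p=\sum_{L\le J}L^p\tilde u_L(x)$, and let $n$ be the integer with $n<p\le n+1$. By \eqref{peetre} and H\"older's inequality in $L$,
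\begin{align*}
|\nabla^jg(y)|&\lesssim\ang{Ky}^{10}U\nu^j\qquad(0\le j\le n),\\
|\nabla^ng(y)-\nabla^ng(0)|&\lesssim\ang{Ky}^{10}U\nu^p|y|^{p-n}.
\end{align*}
The derivatives of $F$ of order at most $n$ are locally H\"older continuous of order $p-n$, with polynomially growing constants. Apply the chain rule to $F(U^{-1}g(\cdot/\nu))$ and use the homogeneity of $F$. It follows that $F(g(y))$ differs from its Taylor polynomial of degree $n$ by $O(\ang{Ky}^CU^p\nu^p|y|^p)$. The kernel of $Q_K$ annihilates polynomials, so
\[
|Q_KF(u_{\le J})(x)|\lesssim U^{p-1}\sum_{L\le J}(L/K)^p\tilde u_L(x).
\]
Choose $L'\le J$ maximizing $\tilde u_{L'}(x)$, so that $U\lesssim\log(2K)\,\tilde u_{L'}$. For $L\ge L'$ use $\tilde u_{L'}\le U_L$. For $L<L'$ use $\tilde u_{L'}^{p-1}\tilde u_L\le U_{L'}^{p-1}\tilde u_{L'}$ and sum the geometric series in $L$.
\end{proof}

\subsection{Strichartz estimates}
Space-time norms are taken over $I\times\R^3$ with $I=[0,t_*]\subset[0,1]$, and $\|\cdot\|$ denotes the $L^2_{t,x}$ norm. We use the standard estimates of \cite{GV,LS} in two forms. First, if $g$ has spectrum in $K/2\le|\xi|\le2K$, then
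\begin{equation}\label{str1}
\|e^{-it|\nabla|}g\|_{L^q_tL^\infty_x}\lesssim_q K^{\frac32-\frac1q}\|g\|_2\qquad(q>2).
\end{equation}
Second, let $0<\sigma<1$, $S^\sigma=L_t^{2/\sigma}L_x^{2/(1-\sigma)}$ and $N^\sigma=L_t^{2/(1+\sigma)}L_x^{2/(2-\sigma)}$. With $\Box=\partial_t^2-\Delta$,
\begin{equation}\label{str2}
\|\vec u\|_{L^\infty_t\HH^\sigma}+\|u\|_{S^\sigma}\lesssim\|\vec u(0)\|_{\HH^\sigma}+\|\Box u\|_{N^\sigma}.
\end{equation}
If $\sigma>s_p$, then for some $\delta>0$ the right side also controls $|I|^{-\delta}\|u\|_{L^{2(p-1)}_{t,x}}$.

For a right-continuous $\phi:I\to L^2$, put $g(t)=e^{it|\nabla|}\phi(t)$ and
\[
\|\phi\|_V=\sup_{t\in I}\|g(t)\|_2+\sup_{t_0<\dots<t_n}\Big(\sum_j\|g(t_{j+1})-g(t_j)\|_2^2\Big)^{1/2}.
\]
The embedding $V^2\subset U^q$ of \cite{KT,HHK} gives the following.

\begin{lem}[Transference]\label{transf}
Let $q>2$, let $Y$ be $L^2_x$ or $L^\infty_x$, and let $f$ be a function on $I\times\R^3$. Suppose that $\|f\,e^{-it|\nabla|}g\|_{L^q_tY}\le B\|g\|_2$ for all $g$ with spectrum in a given annulus. Then $\|f\phi\|_{L^q_tY}\lesssim_qB\|\phi\|_V$ for all $\phi$ with spectrum in that annulus.
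\end{lem}

\subsection{Local theory}\label{loc}
H\"older's inequality gives
\begin{equation}\label{diff}
\|F(u)-F(u')\|_{N^\sigma}\lesssim\big\||u|+|u'|\big\|_{L^{2(p-1)}_{t,x}}^{p-1}\|u-u'\|_{S^\sigma}.
\end{equation}
Let $s_p<\sigma<1$. By \eqref{str2}, \eqref{diff} and the contraction principle, data in $\HH^\sigma$ have a unique solution in $C_t\HH^\sigma\cap S^\sigma\cap L^{2(p-1)}_{t,x}$. It exists, with $L^{2(p-1)}_{t,x}$ norm as small as we wish, on an interval whose length depends only on the norm of the data. For $C_0^\infty$ data the solution is global and $\vec u\in C(\R;\HH^2)$ \cite{J}.

\section{A bilinear estimate from null planes}\label{bil}

For $\om\in S^2$, let $\xi_\om^\perp$ and $\nabla_\om^\perp$ be the components of $\xi$ and $\nabla$ orthogonal to $\om$. Put
\[
\|f\|_\om^2=\sup_{r\in\R}\int_I\int_{x\cdot\om=t+r}|f|^2\,dS\,dt .
\]
This norm is invariant under spatial translations.

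\begin{prop}\label{null}
There is $c_1>0$ with the following property. Let $f$ have spectrum in $|\xi|\le c_1K$, and suppose that $\|f\|_{L^\infty_tL^2_x}\le\Phi$ and $\|\nabla^\perp_\om f\|_\om\le\Phi$ for all $\om$. If $g$ has spectrum in $K/2\le|\xi|\le2K$, then
\[
\|f\,e^{-it|\nabla|}g\|\lesssim\log(2K)\,\Phi\,\|g\|_2 .
\]
\end{prop}

\begin{proof}
For $\alpha=2^{-j}$, partition $S^2$ into a family $\mathcal C_j$ of caps by projecting the dyadic squares of side $\alpha$ from the faces of the unit cube. For $\kappa\in\mathcal C_j$, choose $\om_\kappa\in\kappa$ and let $\hat\kappa$ be the parent of $\kappa$. Let $g_\kappa$ be the part of $g$ with $\xi/|\xi|\in\kappa$, and put $\phi_\kappa=e^{-it|\nabla|}g_\kappa$. Let $f^\kappa$ be the result of applying the multiplier $m_\kappa(\xi)=\psi(\xi^\perp_{\om_\kappa}/(\alpha K))$ to $f$. Since $f^\kappa=f$ when $j=0$,
\[
f\,e^{-it|\nabla|}g=\sum_{j=1}^{j_0}\sum_{\kappa\in\mathcal C_j}(f^{\hat\kappa}-f^\kappa)\phi_\kappa+\sum_{\kappa\in\mathcal C_{j_0}}f^\kappa\phi_\kappa,\qquad 2^{j_0}=K^2 .
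\]
The term indexed by $\kappa\in\mathcal C_j$ has spectrum in a cone of aperture $O(\alpha)$ about $\om_\kappa$. The terms of each generation are therefore almost orthogonal, and it suffices to bound each of them by $C\Phi\|g_\kappa\|_2$. For the last sum this follows from Bernstein's inequality, which gives $\|f^\kappa\|_\infty\lesssim\alpha K^{3/2}\Phi\le\Phi$.

For the other terms, let $\om\in\kappa$. If $c_1$ is small, then on $|\xi|\le2c_1K$ the symbol $m_{\hat\kappa}-m_\kappa$ is supported where $|\xi_\om^\perp|\sim\alpha K$. Consider
\[
\psi\big(\xi/(c_1K)\big)\,(m_{\hat\kappa}-m_\kappa)(\xi)\,\frac{\xi_\om^\perp}{|\xi_\om^\perp|^2}.
\]
In the variables $(\xi\cdot\om/K,\ \xi_\om^\perp/(\alpha K))$, this is $(\alpha K)^{-1}$ times a test function with uniform bounds. Its kernel thus has $L^1$ norm $O((\alpha K)^{-1})$, and
\begin{equation}\label{pl}
\|f^{\hat\kappa}-f^\kappa\|_\om\lesssim(\alpha K)^{-1}\Phi\qquad(\om\in\kappa).
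\end{equation}
Polar coordinates in $\xi$ and Plancherel's theorem on $\R$ give
\[
\phi_\kappa=\int_\kappa\Psi(x\cdot\om-t,\om)\,d\om,\qquad \int_\kappa\int_\R|\Psi(r,\om)|^2\,dr\,d\om\lesssim K^2\|g_\kappa\|_2^2 .
\]
By Cauchy--Schwarz, $|\phi_\kappa|^2\lesssim\alpha^2\int_\kappa|\Psi(x\cdot\om-t,\om)|^2d\om$. Multiply by $|f^{\hat\kappa}-f^\kappa|^2$, integrate, and use \eqref{pl}.
\end{proof}

\section{Additional regularity for high frequencies}\label{reg}

\subsection{The bootstrap hypotheses}
Fix $s_*<\sigma<s<1$ and $A\ge1$. Let $u$ be a solution with $C_0^\infty$ data and $\|\vec u(0)\|_{\HH^s}\le A$. Constants $C$ and $c>0$ depend only on $p,s,\sigma$ and may change from line to line. Let $N\ge(CA)^C$, put $\mu=(p-1)(1-\sigma)$, and define
\begin{gather*}
E=N^{2(1-\sigma)},\qquad E_K=\max(K,N)^{2(1-\sigma)},\qquad \ell=E^{-\frac{p-1}4}=N^{-\mu/2},\\
M=N^{\frac{4p+\mu}{4p+2}},\qquad\beta_K=\max\big(1,(N/K)^p\big),\qquad \theta_K=E_K^{\frac{p-1}2}K^{\frac{p-5}2}.
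\end{gather*}
The number $M$ need not be dyadic. The condition $\sigma>s_*$ says exactly that $\mu(9p-1)<4p(5-p)$. This is equivalent to $\theta_M=N^{-2c_0}$ with $c_0>0$, and it implies $\mu<\frac{5-p}2\le1$. Hence $N^{1/2}\le M\le N/4$, $\ \ell\ge4/N$, and
\begin{equation}\label{par}
\beta_M^2=M\ell,\qquad\theta_K\le\max(K,N)^{-c}\quad\text{for }K\ge M .
\end{equation}
The function $v=u_{\le N}$ solves
\[
\Box v+F(v)=f,\qquad f:=F(v)-P_{\le N}F(u).
\]
Its energy and momentum densities are $e=\frac12v_t^2+\frac12|\nabla v|^2+G(v)$ and $\mm=-v_t\nabla v$. For $\om\in S^2$ we set
\begin{equation}\label{eom}
e_\om:=e-\om\cdot\mm=\tfrac12(v_t+\om\cdot\nabla v)^2+\tfrac12|\nabla^\perp_\om v|^2+G(v).
\end{equation}
Finally, put $w_K=|\nabla|u_K+i\partial_tu_K$ and $b_L=\|U_L^{p-2}\tilde u_L\|$. The hypotheses on $I$ are:
\begin{align}
&\sup_{t\in I}\int e\,dx\le E,\qquad \sup_{\om,r}\ N\iint_{|x\cdot\om-t-r|\le1/N}e_\om\,dx\,dt\le E,\tag{H1}\label{H1}\\
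&\|w_K\|_V\le E_K^{1/2}\beta_K\quad\text{for }K\ge M,\tag{H2}\label{H2}\\
&b_L\le N^{-c_0}\beta_L\quad\text{for }L<M.\tag{H3}\label{H3}
\end{align}

\begin{prop}\label{boot}
If \eqref{H1}--\eqref{H3} hold on $I$, then they hold on $I$ with their right sides divided by $2$.
\end{prop}

The proof occupies Sections~\ref{reg}--\ref{mor}, throughout which we assume \eqref{H1}--\eqref{H3}. They give $\|v(t)\|_{H^1}\lesssim E^{1/2}$. Use \eqref{H1} for $L\le N/2$, where $u_L=P_Lv$, and \eqref{H2} for $L\ge N$. With Bernstein's inequality we obtain, for all $L$,
\begin{equation}\label{basic}
L\|u_L\|_{L^\infty_tL^2_x}+\|\partial_tu_L\|_{L^\infty_tL^2_x}\lesssim E_L^{1/2},\qquad\|U_L\|_{L^\infty_{t,x}}\lesssim(E_LL)^{1/2}.
\end{equation}

\subsection{Products of low and high frequencies}

\begin{lem}\label{prod}
Let $K\ge M$ and $L\le4K$. If $\phi$ has spectrum in $K/2\le|\xi|\le2K$, then
\begin{align}
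\|\phi\|_{L^2_tL^\infty_x}&\lesssim K^{1+\e}\|\phi\|_V,\label{p1}\\
\|U_L\phi\|+L^{-1}\|\phi\,\partial_tu_{\le L}\|&\lesssim K^\e E_L^{1/2}\|\phi\|_V.\label{p2}
\end{align}
\end{lem}

\begin{proof}
Estimate \eqref{p1} follows from \eqref{str1} and Lemma~\ref{transf} with $q$ close to $2$. For \eqref{p2}, it suffices to prove $\|h\phi\|\lesssim K^\e E_J^{1/2}\|\phi\|_V$ when $J\le L$ and $h$ is a spatial translate of $u_J$ or of $J^{-1}\partial_tu_J$.

If $J\ge N$, place $h$ in $L^2_tL^\infty_x$ using \eqref{p1} and \eqref{H2}. If $2J>c_1K$, place $\phi$ in $L^2_tL^\infty_x$ and use \eqref{basic}.

In the remaining case $u_J=P_Jv$. Since
\[
\nabla^\perp_\om v_t=\nabla^\perp_\om(v_t+\om\cdot\nabla v)-\om\cdot\nabla\,\nabla^\perp_\om v,
\]
the function $\nabla_\om^\perp h$ is a translate of a sum of convolutions of $\nabla^\perp_\om v$ and $v_t+\om\cdot\nabla v$ with kernels $O(\varrho_J)$. So $|\nabla^\perp_\om h|^2$ is dominated by a translate of $\varrho_J*e_\om$. As $J\le N$, the second bound in \eqref{H1} gives $\|\nabla^\perp_\om h\|_\om\lesssim E^{1/2}$. Proposition~\ref{null} now proves the estimate for free waves. Interpolating with $\|h\|_\infty\lesssim(EK)^{1/2}$ gives it in $L^q_tL^2_x$, with $q>2$ close to $2$, at a cost of $K^\e$. Then apply Lemma~\ref{transf}.
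\end{proof}

Apply \eqref{p2} to translates of $|\nabla|^{-1}w_K$, whose real part is $u_K$. For $K\ge M$ this gives
\[
b_K\le\|U_K\|_{L^\infty_{t,x}}^{p-3}\|U_K\tilde u_K\|\lesssim(E_KK)^{\frac{p-3}2}K^{\e-1}E_K\beta_K=K^\e\theta_K\beta_K .
\]
Together with \eqref{par} and \eqref{H3}, it follows that
\begin{equation}\label{b}
b_L\lesssim\max(L,N)^{-c}\beta_L\qquad\text{for all }L.
\end{equation}

\subsection{The nonlinear estimate}

\begin{lem}\label{nl}
Let $K\ge M$ and $J\le K$. If $\phi$ has spectrum in $K/4\le|\xi|\le4K$, then
\begin{align}
\Big|\iint F(u_{\le J})\phi\Big|&\lesssim K^\e\|U_J\phi\|\sum_{L\le J}(L/K)^pb_L,\label{n1}\\
\Big|\iint F(u)\phi\Big|&\lesssim K^{-c}\beta_K\Big(\|U_K\phi\|+K^{-1}E_K^{1/2}\|\phi\|_{L^2_tL^\infty_x}\Big).\label{n2}
\end{align}
\end{lem}

\begin{proof}
Since $\phi=Q_K\phi$, estimate \eqref{n1} follows from Lemma~\ref{comp} and Cauchy--Schwarz. By \eqref{b}, its case $J=K$ is bounded by the right side of \eqref{n2}. Next,
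\[
|F(u)-F(u_{\le K})|\lesssim\sum_{L>K}\big(U_K^{p-1}\tilde u_L+L^\e\tilde u_L^p\big).
\]
For $L>K$ we have $\iint U_K^{p-1}\tilde u_L|\phi|\le b_L\|U_K\phi\|$. By \eqref{basic} we also have
\[
\iint\tilde u_L^p|\phi|\le\|\tilde u_L^{p-1}\|\,\|\tilde u_L\|_{L^\infty_tL^2_x}\|\phi\|_{L^2_tL^\infty_x}\lesssim b_L\,K^{-1}E_K^{1/2}\|\phi\|_{L^2_tL^\infty_x}.
\]
Finally, $\sum_{L>K}L^\e b_L\lesssim K^{-c}\beta_K$ by \eqref{b}.
\end{proof}

We can now improve \eqref{H2}. We have $\partial_t(e^{it|\nabla|}w_K)=-ie^{it|\nabla|}P_KF(u)$. By duality, the $2$-variation of $e^{it|\nabla|}w_K$ is the supremum of $|\iint F(u)\overline{P_K\phi}|$ over
\[
\phi=\sum_j1_{[t_j,t_{j+1})}e^{-it|\nabla|}g_j,\qquad\sum_j\|g_j\|_2^2=1 .
\]
These functions satisfy $\|\phi\|_V\lesssim1$. So \eqref{n2} and Lemma~\ref{prod} give, for $K\ge M$,
\[
\|w_K\|_V\lesssim AK^{1-s}+K^{-c}E_K^{1/2}\beta_K\lesssim(AN^{\sigma-s}+N^{-c})E_K^{1/2}\beta_K .
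\]
This improves \eqref{H2} by the required factor.

\section{Almost conservation of energy and flux}\label{cons}

The next lemma controls every error caused by $f$.

\begin{lem}\label{force}
Let $\chi$ have spectrum in $|\xi|\le N/4$ and satisfy $|\chi|+N^{-1}|\partial_t\chi|\le1$. Let $Z$ be $\partial_t$, $\partial_{x_j}$, or multiplication by $N$. Then
\[
\Big|\iint\chi\,(Zv)\,f\,dx\,dt\Big|\lesssim N^{-c}E .
\]
The same bound holds over each subinterval $[0,t]\subset I$.
\end{lem}

\begin{proof}
For $K\ge N/2$, the function $Zu_K$ is the real or imaginary part of a function to which Lemma~\ref{prod} applies, with $V$ norm $O(E_K^{1/2})$. The same is true of its translates. Put $h=u-v=\sum_{K\ge2N}u_K$ and $\phi=(1-P_{\le N})(\chi Zv)$. The integral equals
\[
\iint\phi F(u)-\iint\chi(Zv)\big[F(u)-F(v)-F'(v)h\big]-\iint\chi(Zv)F'(v)h .
\]

\emph{First term.} The function $u_{\le N/4}$ does not contribute to $\phi$. Thus $|\phi|$ is dominated by an average of translates of $|Zu_{N/2}|+|Zu_N|+|Zu_{2N}|$. Its spectrum lies in $N\le|\xi|\le3N$, so \eqref{n2} and Lemma~\ref{prod} bound this term by $CN^{-c}E$.

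\emph{Second term.} The bracket is $O(|v|^{p-2}h^2+|h|^p)$. This term is therefore at most a constant times
\[
\|hZv\|\,\big(\||v|^{p-2}h\|+\||h|^{p-1}\|\big).
\]
By \eqref{p2}, $\|hZv\|\lesssim NE^{1/2}\sum_{K\ge2N}K^{\e-\sigma}\lesssim N^\e E$. By \eqref{b}, the other factor is at most a constant times
\[
\sum_{K\ge2N}b_K+\Big(\sum_{K\ge2N}b_K^{1/(p-1)}\Big)^{p-1}\lesssim N^{-c}.
\]

\emph{Third term.} Here $(Zv)F'(v)$ is a constant multiple of $Z(F(v))$, and we move $Z$ onto $\chi h$. If $Z=\partial_t$ there are boundary terms, bounded by
\[
\|F(v)\|_2\|h\|_2\lesssim\|v\|_6^3\|v\|_\infty^{p-3}N^{-\sigma}\lesssim\theta_NE .
\]
For $K\ge2N$, the function $Z(\chi u_K)$ has spectrum in $K/4\le|\xi|\le4K$ and is $O(|Zu_K|+N|u_K|)$. Apply \eqref{n1} with $J=N$, then \eqref{p2} and \eqref{b}. We get
\[
\sum_{K\ge2N}\Big|\iint F(v)Z(\chi u_K)\Big|\lesssim\sum_{K\ge2N}K^\e E^{1/2}E_K^{1/2}(N/K)^pN^{-c}\lesssim N^{-c}E.\qedhere
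\]
\end{proof}

We now improve \eqref{H1}. By H\"older's and Sobolev's inequalities, $\|v\|_{p+1}^{p+1}\lesssim\|v\|_{\dot H^{s_p}}^{p-1}\|\nabla v\|_2^2$. Hence
\[
\int e(0)\,dx\lesssim A^{p+1}N^{2(1-s)}\le N^{-c}E .
\]
We have $\partial_te+\operatorname{div}\mm=v_tf$. Lemma~\ref{force} with $\chi=1$ then gives $\sup_I\int e\,dx\lesssim N^{-c}E$.

For the flux, choose a Schwartz function $\eta\ge0$ on $\R$ with $\eta\ge1$ on $[-1,1]$ and with spectrum in $[-\frac14,\frac14]$. Let $\chi$ be the integral of $\eta$ from $-\infty$ to $N(x\cdot\om-t-r)$. Then
\[
\int\chi e\,dx\,\Big|_0^{t_*}+\iint N\eta\big(N(x\cdot\om-t-r)\big)e_\om=\iint\chi v_tf .
\]
By Lemma~\ref{force}, the flux in \eqref{H1} is also $O(N^{-c}E)$.

\section{An interaction Morawetz estimate}\label{mor}

It remains to improve \eqref{H3}. A prime will denote evaluation at a second point $(t',x')$, and $G$ will stand for $G(v)$. Define
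\[
\I=ee'-\mm\cdot\mm' .
\]
Since $|\mm|\le e-G$, we have $\I\ge Ge'$ and $\I\ge G'e$. Choose $\om=\om(t,x)\in S^2$ with $\mm=|\mm|\om$. Considering the two signs of $\om\cdot\mm'$ and using \eqref{eom}, we find
\begin{equation}\label{Ilow}
\I\ge\tfrac12e\,e_\om'\ge\tfrac14e\,\big(|\nabla_\om^\perp v'|^2+G'\big).
\end{equation}
We use the coordinates $z=(t/2,x)$ and the \emph{Euclidean} structure of $\R^4$. The factor $\frac12$ is what makes the terms in \eqref{pos} below positive. For $k=z-z'$, let $\rho=(\ell^2+|k|^2)^{1/2}$.

\begin{prop}\label{inter}
For $0<\e<1$,
\[
\mathcal M:=\iint_{t,t'\in I}\rho^{\e-2}\,\I\,dz\,dz'\lesssim_\e E^2 .
\]
\end{prop}

\begin{proof}
Note that $\mathcal M$ is finite by \eqref{H1}.

\emph{Step 1: the energy-momentum tensor.} Put
\begin{gather*}
g=\operatorname{diag}(-\tfrac14,1,1,1),\qquad a=g\nabla_zv=(-\tfrac12v_t,\nabla v),\\
\lambda=\tfrac12(v_t^2-|\nabla v|^2)-G,\qquad T=a\otimes a+\lambda g .
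\end{gather*}
Then $|T|\lesssim e$ and $\operatorname{div}_zT=-fa$. By the equation for $v$,
\begin{equation}\label{lam}
\lambda=W+\Lambda,\qquad W=\tfrac{p-1}2G,\qquad\Lambda=\tfrac14\Box(v^2)-\tfrac12vf .
\end{equation}
In particular $|\Lambda|=|\lambda-W|\lesssim e$ pointwise. Let $\tilde T=a\otimes a+Wg$.

\emph{Step 2: the identity.} Let $\eta\ge0$ be an even Schwartz function on $\R^3$ with integral $1$ and spectrum in the unit ball. Let $\varphi$ and $\kappa$ be the spatial convolutions of $\e^{-1}\rho^\e$ and $\rho^{\e-2}$ with $\ell^{-3}\eta(\cdot/\ell)$. They are even functions of $k$ with spectrum in $|\xi|\le N/4$, and
\[
\kappa\sim\rho^{\e-2},\qquad|\nabla^j\kappa|\lesssim\rho^{\e-2-j},\qquad|\nabla^{j+1}\varphi|\lesssim\rho^{\e-1-j}\qquad(j\ge0).
\]
For symmetric matrices $S,S'$, and with $H=\nabla^2\varphi(k)$, define
\[
R_k(S,S')=\tr S'\,\tr(HS)+\tr S\,\tr(HS')-2\tr(HSS').
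\]
Consider the vector field $X(z)=\int(\tr T'\,\mathrm{Id}-T')\nabla\varphi(z-z')\,dz'$. It satisfies $|X|\lesssim E$ and $|\nabla_zX|\lesssim E/\ell$. By symmetry in $z$ and $z'$,
\[
\iint R_k(T,T')\,dz\,dz'=2\int T^{\alpha\beta}\partial_\alpha X_\beta\,dz .
\]
Integrate by parts. The boundary terms are $O(E^2)$, and $\int f\,a\cdot X\,dz=O(E^2)$ by Lemma~\ref{force}. Hence
\begin{equation}\label{id}
\Big|\iint R_k(T,T')\,dz\,dz'\Big|\lesssim E^2 .
\end{equation}

\emph{Step 3: positivity.} For a subspace $Y\subset\R^4$ with orthogonal projection $\pi$, let
\[
\B_Y(S,S')=\tr(\pi S)\tr(\pi S')-\tr(\pi S\pi S').
\]
Let $\tau=(2-\e)|k|^2/\rho^2\in[0,2-\e]$. The Hessian of $\e^{-1}\rho^\e$ is $\rho^{\e-2}(\mathrm{Id}-\tau\,k\otimes k/|k|^2)$. With this matrix in place of $H$, the form $R_k$ equals
\[
\rho^{\e-2}\big[(2-\tau)\B_{\R^4}+\tau\B_{k^\perp}\big].
\]
Suppose $\dim Y\in\{3,4\}$. The compression of $g$ to $Y$ has one eigenvalue in $[-\frac14,1]$, and its other eigenvalues equal $1$. Therefore
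\begin{equation}\label{pos}
\B_Y(a\otimes a,a'\otimes a')=|\pi a\wedge\pi a'|^2,\qquad\B_Y(a\otimes a,g)\ge\tfrac34|\pi a|^2,\qquad\B_Y(g,g)\ge1 .
\end{equation}
Averaging over spatial translations of $k$ against $\eta$, we obtain
\begin{equation}\label{pos2}
R_k(\tilde T,\tilde T')\ge\e\kappa\,\B_{\R^4}(\tilde T,\tilde T')\gtrsim\kappa\big(|a\wedge a'|^2+Ge'+G'e\big).
\end{equation}
Next put $D=\lambda+2G$. From $e=v_t^2-\lambda=|\nabla v|^2+\lambda+2G$ we get
\[
2\I=|v_t\nabla v'-v_t'\nabla v|^2+\lambda D'+\lambda'D+2Ge'+2G'e .
\]
By \eqref{lam}, this is at most $C(|a\wedge a'|^2+Ge'+G'e)+\Lambda D'+\Lambda'D$. Combine this with \eqref{pos2} and $T=\tilde T+\Lambda g$. For some $\delta=\delta(\e)>0$ we arrive at
\begin{equation}\label{ptw}
2\delta\kappa\,\I\le R_k(T,T')+\Lambda'\,Q(z,k)+\Lambda\,Q(z',k),
\end{equation}
where
\[
Q(z,k)=\delta\kappa(k)D(z)-R_k\big(\tilde T(z)+\tfrac12\Lambda(z)g,\ g\big).
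\]
The function $Q$ is even in $k$, and $|\nabla_k^jQ|\lesssim\rho^{\e-2-j}e(z)$.

\emph{Step 4: the lower order term.} Let $q(z')=\int Q(z,z-z')\,dz$. By \eqref{id} and \eqref{ptw},
\[
\mathcal M\lesssim E^2+\Big|\int q\Lambda\,dz'\Big| .
\]
We now insert the formula \eqref{lam} for $\Lambda$. The function $q$ has spectrum in $|\xi|\le N/4$, and $|q|+\ell|\partial_tq|\lesssim E/\ell$. So Lemma~\ref{force} with $Z=N$ gives $|\int qvf|\lesssim E^2/(N\ell)\le E^2$.

In $\int q\,\Box(v^2)$ we integrate by parts twice. By Hardy's inequality, the boundary terms at $t'\in\{0,t_*\}$ are at most a constant times
\[
\int e(z)\,|t-t'|^{\e-1}\int\Big(\frac{|v'||v_t'|}{|x-x'|}+\frac{|v'|^2}{|x-x'|^2}\Big)dx'\,dz\lesssim E^2 .
\]
The interior term is $O(\iint\rho^{\e-4}|v'|^2e)$. For every $\delta_1>0$,
\begin{equation}\label{young}
|v'|^2\le\delta_1\rho^2G'+C(\delta_1)\,\rho^{-\frac4{p-1}} .
\end{equation}
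Since $G'e\le\I$, the first part contributes $O(\delta_1\mathcal M)$, which we absorb. The second contributes at most a constant times
\[
E\int_{\R^4}\rho^{\e-4-\frac4{p-1}}\,dk\lesssim E\,\ell^{-\frac4{p-1}}=E^2 .\qedhere
\]
\end{proof}

We pass to equal times by means of the local energy inequality.

\begin{lem}\label{equal}
For $R\ge\ell$,
\[
\int_I\iint_{|x-x'|\le3R}\I\big|_{t'=t}\,dx\,dx'\,dt\lesssim N^\e R\,E^2 .
\]
\end{lem}

\begin{proof}
For $R\ge1$ this follows from \eqref{H1}, so let $R\le1$. Fix $(t,x)$. Local conservation of energy and momentum reads
\[
\partial_{t'}\I+\operatorname{div}_{x'}\mathcal J=f'\,(e\,v_t'+\mm\cdot\nabla v').
\]
Because $|\mm|\le e$ and $G\ge0$, the dominant energy condition gives $|\mathcal J|\le\I$.

Take a Schwartz function $\zeta\ge0$ with spectrum in the unit ball and $\zeta\ge1$ on $|x|\le3$. Multiply the identity by
\[
\Gamma=\big(1-\tfrac{t-t'}R\big)_+\,\zeta\big(\tfrac{x-x'}R\big).
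\]
Integrate over $x'\in\R^3$ and $0\le t'\le t$, and then over $(t,x)\in I\times\R^3$. The boundary term at $t'=t$ dominates the quantity in the lemma. There are three other contributions.
\begin{itemize}
\item The boundary term at $t'=0$ vanishes unless $t\le R$, so it is $O(RE^2)$.
\item The first derivatives of $\Gamma$ are $O(R^{1-\e}\rho^{\e-2})$, since $|t-t'|\le R$ and $\ell\le R$. They contribute $O(R^{1-\e}\mathcal M)$.
\item The source is $\iint f'(\chi_0v_t'+\sum_j\chi_j\partial_jv')\,dx'dt'$, where $(\chi_0,\dots,\chi_3)=\int_{t'}^{t_*}\!\int\Gamma\,(e,\mm)\,dx\,dt$. These coefficients have spectrum in $|\xi|\le N/4$ and are $O(RE)$, and their time derivatives are $O(E)$. By Lemma~\ref{force} the source is $O(RE^2)$.
\end{itemize}
Now apply Proposition~\ref{inter} and use $R^{-\e}\le N^\e$.
\end{proof}

\begin{lem}\label{low}
For $L\le N/2$ we have $\|U_L\tilde u_L\|^2\lesssim N^\e L^{-2}(1+L\ell)E^2$.
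\end{lem}

\begin{proof}
Let $0<r\le R$, and let $D_r\subset D_R$ be concentric discs in a plane orthogonal to $\om$. Poincar\'e's inequality on the intermediate dyadic discs gives
\[
r^{-2}\int_{D_r}v^2\lesssim\log(2R/r)\int_{D_R}|\nabla_\om^\perp v|^2+R^{-2}\int_{D_R}v^2 .
\]
As in \eqref{young}, the last term is $O(\int_{D_R}G+R^{-4/(p-1)})$.

Fix $J\le L$ and $y\in\R^3$, and take $r=1/J$ and $R=r+\ell+|y|$. Then $R^{-4/(p-1)}\le E$. Average the last inequality over the planes that meet $B(x+y,r)$. We obtain
\[
J^3\int_{B(x+y,1/J)}v^2\lesssim J\log(2JR)\int_{B(x,3R)}\big(|\nabla^\perp_\om v|^2+G\big)+E .
\]
Choose $\om=\om(t,x)$ as in \eqref{Ilow}, multiply by $e(t,x)$ and integrate. Lemma~\ref{equal} gives
\[
\iint e(t,x)\,J^3\int_{B(x+y,1/J)}v^2\ dx\,dt\lesssim N^\e(1+J\ell)\ang{Jy}^2E^2 .
\]
Averaging against $\varrho_J(y)\,dy$ yields
\begin{equation}\label{ev}
\iint e\,(\varrho_J*v^2)\lesssim N^\e(1+J\ell)E^2 .
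\end{equation}
Since $u_J=P_Jv$, we have $\tilde u_J^2\lesssim\varrho_J*v^2$. For $L\ge2$ we also have $\tilde u_L^2\lesssim L^{-2}\varrho_L*e$. Hence
\[
\|U_L\tilde u_L\|^2\lesssim L^{-2}\log(2L)\sum_{J\le L}\iint e\,(\varrho_L*\varrho_J*v^2),
\]
and \eqref{ev} applies because $\varrho_L*\varrho_J\lesssim\varrho_J$. The case $L=1$ follows from \eqref{basic}.
\end{proof}

Now let $L<M$. By \eqref{basic}, Lemma~\ref{low} and \eqref{par},
\[
b_L\le\|U_L\|_{L^\infty_{t,x}}^{p-3}\|U_L\tilde u_L\|\lesssim N^\e\theta_L(M\ell)^{1/2}=N^\e\theta_M\beta_M(M/L)^{\frac{5-p}2}\le N^{\e-2c_0}\beta_L .
\]
Taking $\e=c_0/2$ improves \eqref{H3}. The proof of Proposition~\ref{boot} is complete.

\section{Proof of Theorem~\ref{main}}\label{end}

Let $u$ be as in Section~\ref{reg}, and take $N\sim(CA)^C$. Divide each quantity in \eqref{H1}--\eqref{H3} by its stated bound, and take the supremum of these ratios. The result is continuous in $t_*$. For \eqref{H2}, this is because enlarging $I$ by an interval $I'$ changes each $\|w_K\|_V$ by $O(\|F(u)\|_{L^1(I';L^2)})$. At $t_*=0$ the supremum is at most $\frac12$, by the bounds on the data in Sections~\ref{reg} and~\ref{cons}. Proposition~\ref{boot} therefore shows that \eqref{H1}--\eqref{H3} hold on $[0,1]$.

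By \eqref{basic}, for every $s'<\sigma$,
\[
\sup_{0\le t\le1}\|\vec u(t)\|_{\HH^{s'}}\lesssim E^{1/2}\le CA^C .
\]
Since $\sigma$ may be taken arbitrarily close to $s$, this holds for all $s'<s$. For $T\ge1$, apply it to $T^{2/(p-1)}u(\pm Tt,Tx)$. This rescaling changes Sobolev norms by at most a power of $T$. We obtain the polynomial bound of Theorem~\ref{main} for $C_0^\infty$ data.

Finally, fix $T$, a bounded subset of $\HH^s$, and $s'\in(s_p,s)$. The solutions with $C_0^\infty$ data in this set are uniformly bounded in $\HH^{s'}$ on $[-T,T]$. By Section~\ref{loc}, we can split $[-T,T]$ into a fixed number of intervals on which all of them are small in $L^{2(p-1)}_{t,x}$. On each interval, use \eqref{str2} and \eqref{diff} at regularity $s$. It follows that the solution map is Lipschitz from these data into $C([-T,T];\HH^s)\cap S^s\cap L^{2(p-1)}_{t,x}$. By density it extends to all data in $\HH^s$. The limits solve \eqref{eq} and obey the same bounds, and by uniqueness they extend the local solutions. \qed

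\end{document}
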